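\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\tn}[1]{{|\!|\!|#1|\!|\!|}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The Stochastic Stability Threshold and the Roll--Streak Instability\\ of 3D Couette Flow via an Averaging Principle}
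\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Navier--Stokes equations on $\T\times\R\times\T$ near Couette flow, with small viscosity $\nu$ and smooth white-in-time forcing of the $x$-dependent modes. We show that on the viscous time scale the critical noise amplitude is exactly $\nu^{7/6}$. For amplitude $\epsilon\nu^{7/6}$, with $\epsilon$ arbitrary, the streaks and the rescaled rolls converge to the solution of a closed, deterministic, $\nu$-independent system, as long as the streaks stay in a fixed neighborhood of Couette flow. The Reynolds stress in this system acts at leading order. It is a nonlinear function of the streak, given by the scattering data of the linearized Euler equations. Asymptotically weaker noise leaves Couette flow unchanged in the limit. We also exhibit a noise which by itself creates no streak, and for which Couette flow is nonlinearly stable at small $\epsilon$ and nonlinearly unstable at a larger $\epsilon$. This derives from the Navier--Stokes equations an instance of the roll--streak instability predicted by Stochastic Structural Stability Theory (S3T).
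\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We study the randomly forced Navier--Stokes equations
\begin{equation}\label{NS}
dv+(v\cdot\nabla v+\nabla p-\nu\Delta v)\,dt=\epsilon\nu^{7/6}\sum_{j=1}^d g_j\,dW^j_t,\qquad \nabla\cdot v=0,
\end{equation}
for $(x,y,z)\in\T\times\R\times\T$, near the Couette flow $v_E=(y,0,0)$. Here $\T=\R/2\pi\mathbb Z$, the $W^j$ are independent Brownian motions, and the fields $g_j$ have zero average in $x$. Arbon and Bedrossian \cite{AB} considered the two-dimensional analogue of this problem, and their work raises two questions. How strong can the noise be before it changes the laminar flow? At that strength, is there a closed equation for the mean flow, as physical theories assume? We answer both questions in three dimensions.

Write $\overline{\phi}$ for the average of $\phi$ in $x$, $P_{\neq}\phi=\phi-\overline\phi$, and $w^\perp=(w^2,w^3)$ for a vector $w$. We decompose
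\begin{equation}\label{decomp}
v=\big(y+\theta^\nu,\ \nu V^\nu\big)+\nu w,\qquad \overline w=0 .
\end{equation}
The \emph{streak} $\theta^\nu$ and the \emph{roll} $V^\nu=(V^{\nu,2},V^{\nu,3})$ are functions on $\Sigma=\R\times\T$. They evolve in the slow time $s=\nu t$, while $w$ is fast. Let $U^\nu=y+\theta^\nu$ and $f=\overline{w\cdot\nabla w}$, and let $\PP$ be the Leray projector on $\Sigma$. Then \eqref{NS} becomes
\begin{equation}\label{fastslow}
\begin{cases}
\partial_s\theta^\nu+V^\nu\cdot\nabla(y+\theta^\nu)=\Delta\theta^\nu-\nu f^1,\\
\partial_sV^\nu+\PP(V^\nu\cdot\nabla V^\nu+f^\perp)=\Delta V^\nu,\\
dw+\big[U^\nu\partial_xw+(w\cdot\nabla U^\nu)e_1+\nabla p-\nu\Delta w\big]dt\\
\qquad=-\nu\big[P_{\neq}(w\cdot\nabla w)+V^\nu\cdot\nabla w+w\cdot\nabla V^\nu\big]dt+\epsilon\nu^{1/6}\sum_jg_j\,dW^j_t .
\end{cases}
\end{equation}
Our main theorem states that $(\theta^\nu,V^\nu)$ converges as $\nu\to0$ to the solution of the averaged system
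\begin{equation}\label{avg}
\begin{cases}
\partial_s\theta+V\cdot\nabla(y+\theta)=\Delta\theta,\\
\partial_sV+\PP\big(V\cdot\nabla V+\epsilon^2F[\theta]\big)=\Delta V,\qquad\nabla\cdot V=0,
\end{cases}
\end{equation}
where the force $F[\theta]$, defined next, does not depend on $\nu$.

\subsection{Assumptions and Set-Up}

Each $g_j$ is real, divergence free and in $H^\infty=\bigcap_nH^n$. It is a trigonometric polynomial in $x$ with $\overline{g_j}=0$. Initial perturbations are deterministic, divergence free and in $H^\infty$, and $v$ is the maximal strong solution (see Appendix \ref{app}). Throughout,
\[
\gamma=\tfrac1{100},\qquad \cY^\beta=H^{4+3\gamma+\beta}(\Sigma)\times\{V\in H^{2+4\gamma+\beta}(\Sigma):\nabla\cdot V=0\},\qquad \cY=\cY^0 .
\]

Fix a streak $\theta$ and put $U=y+\theta$. Let $w_j$ solve the linearized Euler equations
\[
\partial_tw_j+U\partial_xw_j+(w_j\cdot\nabla U)e_1+\nabla p=0,\qquad\nabla\cdot w_j=0,\qquad w_j(0)=g_j .
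\]
Its \emph{scattering amplitudes} $a_{j,k}$ are defined by the $L^2$ limit
\begin{equation}\label{scat}
\lim_{t\to\infty}w_j^3\big(t,x+tU(y,z),y,z\big)=\sum_{k\ne0}a_{j,k}(y,z)e^{ikx}.
\end{equation}
Let $\bt=(-\partial_zU/\partial_yU,1)$, which is tangent to the level curves of $U$, and let $c_*=\int_0^\infty e^{-2r^3/3}dr$. We set
\begin{equation}\label{closure}
\cT[\theta]=c_*|\nabla U|^{-2/3}\sum_{j,k}|k|^{-2/3}|a_{j,k}|^2,\qquad F[\theta]=\nabla\cdot\big(\cT[\theta]\,\bt\otimes\bt\big).
\end{equation}

\begin{proposition}\label{prop:wp}
There is an absolute constant $c_0>0$ such that the limit \eqref{scat} exists whenever $\|\theta\|_{H^{3+3\gamma}}\le2c_0$. For every $\epsilon\geq 0$ and all data in $\cY$ with $\|\theta_{in}\|_{H^{3+3\gamma}}<2c_0$, system \eqref{avg} has a unique local solution, continuous with values in $\cY$. It exists until $\|\theta\|_{H^{3+3\gamma}}$ reaches $2c_0$.
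\end{proposition}

\subsection{The Main Results}

\begin{theorem}[Averaging principle]\label{thm:main}
There is an absolute constant $\kappa>0$ with the following property. Fix $T,M>0$. Let $0\le\epsilon\le M$ and
\[
v(0)=(y+\theta_{in},\nu V_{in})+\nu w_{in},\qquad \overline{w_{in}}=0,\qquad\|w_{in}\|_{H^2}\le M .
\]
Suppose that the solution of \eqref{avg} with data $(\theta_{in},V_{in})$ satisfies
\[
\|\theta(s)\|_{H^{3+3\gamma}}\le c_0,\qquad\|(\theta,V)(s)\|_{\cY}\le M\qquad(0\le s\le T).
\]
Then for every $n$ and every $\nu<1/2$, with probability at least $1-C_n\nu^n$, the solution of \eqref{NS} is smooth on $[0,T/\nu]$ and
\[
\sup_{s\le T}\big(\|\theta^\nu-\theta\|_{L^2}+\|V^\nu-V\|_{L^2}\big)\le C\nu^\kappa,\qquad
\sup_{t\le T/\nu}\|P_{\neq}v\|_{L^2}\le C\nu\log(1/\nu).
\]
The constants $C$ and $C_n$ depend only on $T$, $M$ and the $g_j$, and $C_n$ also on $n$.
\end{theorem}

No smallness is imposed on $\epsilon$, $V_{in}$ or $w_{in}$. The constants are uniform, so $\epsilon$ may depend on $\nu$. This identifies the threshold.

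\begin{corollary}[The threshold is $\nu^{7/6}$]\label{cor}
Let $v(0)=v_E$, and let $T>0$ be arbitrary.
\begin{enumerate}
\item[(i)] If $\epsilon=\epsilon(\nu)\to0$, then $\sup_{t\le T/\nu}\|v-v_E\|_{L^2}\to0$ in probability.
\item[(ii)] Suppose that $\epsilon>0$ is fixed and that $\cT[0]$ depends on $z$. Then there are $\delta>0$ and $T'\le T$ such that $\|v(T'/\nu)-v_E\|_{L^2}\ge\delta$ with probability tending to one.
\end{enumerate}
\end{corollary}

An example for (ii) is the single field $g=\chi(y)(\sin x\sin z,\,0,\,\cos x\cos z)$ with $\chi\neq0$. Couette flow transports it passively, and $\cT[0]=\frac12c_*\chi^2\cos^2z$.

If the noise is invariant under translations in $z$, then $F[0]=0$ and Couette flow is an equilibrium of \eqref{avg}. Without noise this equilibrium is stable. The noise can destabilize it.

\begin{theorem}[Noise-induced instability]\label{thm:inst}
Let $\epsilon_2>2/\sqrt{c_*}$. There are $\epsilon_1\in(0,\epsilon_2)$ and a complex $\chi\in C_c^\infty(\R)$ with $\|\chi\|_{L^2}=1$ such that the following holds for the single noise field
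\begin{equation}\label{onemode}
g=2\,\mathrm{Re}\big(\chi(y)e^{ix}\big)e_3
\end{equation}
and data $v(0)=(y+\theta_{in},\nu V_{in})$.
\begin{enumerate}
\item[(i)] Let $\epsilon\le\epsilon_1$. There are $C,\rho_0>0$ such that, if $\|(\theta_{in},V_{in})\|_{\cY}\le\rho$ with $0<\rho\le\rho_0$, then for every $T$ we have $\sup_{t\le T/\nu}\|v-v_E\|_{L^2}\le C\rho$ with probability tending to one.
\item[(ii)] Let $\epsilon=\epsilon_2$. There is $\delta>0$ such that, for every $\rho>0$, some data with $\|(\theta_{in},V_{in})\|_{\cY}\le\rho$ and some $T$ give $\|v(T/\nu)-v_E\|_{L^2}\ge\delta$ with probability tending to one.
\end{enumerate}
\end{theorem}

\begin{remark}
Departure from Couette flow means here the formation of streaks of size independent of $\nu$. We do not follow these streaks out of the ball of radius $c_0$, and we say nothing about their breakdown to turbulence. The results cover times $T/\nu$ with $T$ fixed, in a domain without walls. The exponent $\kappa$ given by the proof is small, and we have not tried to optimize it.
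\end{remark}

\subsection{Literature Review}

\subsubsection{Quantitative Stability}
For the unforced problem on $\T\times\R\times\T$, Bedrossian, Germain and Masmoudi proved stability for Gevrey perturbations of size $c\nu$ \cite{BGM20} and for Sobolev perturbations of size $c\nu^{3/2}$ \cite{BGM17}. They also described the growth of streaks from larger Gevrey data \cite{BGM22}. Wei and Zhang \cite{WZ} reached $c\nu$ in $H^2$, and Chen, Wei and Zhang \cite{CWZ} treated the channel. In these works the $x$-dependent modes decay after a time of order $\nu^{-1/3}$. In our setting they have size $\nu$, with a constant that need not be small, during the whole interval $[0,T/\nu]$.

We borrow several devices from these papers. Coordinates adapted to the streak, bounded ``ghost'' multipliers, and a weight that follows transient growth until viscosity takes over all appear in \cite{BGM17,BGM20}. Our unknown $u^2$ is the good unknown of \cite{WZ}, and our $\partial_z$ is the good derivative used there.

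Much less is known under persistent forcing. Masmoudi, Raees and Zhao \cite{MRZ} treat deterministic forces in two dimensions. The linear amplification of noise by three-dimensional shear flows was computed in \cite{FI93,BD}. It is strongest for forces acting directly on the rolls, which are absent from \eqref{NS}. The threshold $\nu^{7/6}$ is a nonlinear effect.

\subsubsection{Fast--Slow Systems}
We freeze the slow variable on short time intervals, following Khasminskii \cite{Kh}; see \cite{Ce} for stochastic PDE. The closest result is \cite{AB}, for a two-dimensional channel with Navier boundary conditions. There the $x$-dependent noise has size $\nu^{3/4+}$, or $\nu^{5/6+}$ if one wants to reach times of order $\nu^{-1}$. The averaged equation of \cite{AB} still depends on $\nu$, and it describes a correction to the mean flow of size $o(\nu^{1/2})$. We follow that paper in combining deterministic energy estimates with stopping times and the exponential martingale inequality. To our knowledge, Theorem \ref{thm:main} is the first averaging principle for a three-dimensional shear flow in which the Reynolds stress due to random forcing changes the mean flow at leading order.

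\subsubsection{Relationship with S3T and Vortex--Wave Interaction}
S3T \cite{FI03} discards the term $P_{\neq}(w\cdot\nabla w)$ in \eqref{fastslow} and replaces $f$ by its expectation. In two dimensions, Bouchet, Nardini and Tangarife \cite{BNT} obtained a closely related kinetic equation by formal averaging. Our proof justifies both steps at the critical amplitude and computes the inviscid limit of the stress. Farrell and Ioannou \cite{FI12} found numerically that Couette flow has a roll--streak instability within S3T, and it was then seen in direct simulations at Reynolds number $400$ \cite{FIN}. Theorem \ref{thm:inst} proves an instability of this kind for a particular noise.

The exponent $7/6$ also occurs in the formal vortex--wave interaction theory of Hall and Smith \cite{HS91}, applied to Couette flow by Hall and Sherwin \cite{HS10}. There it is the amplitude of a neutral wave whose stress concentrates on one critical layer. Formula \eqref{closure} can be read as a superposition of such stresses over all level curves of $U$. No neutral wave is needed, because white noise excites every phase speed.

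\subsubsection{Physical Interpretation}
The following picture is heuristic. Noise accumulates during the enhanced dissipation time $\nu^{-1/3}$, so the fluctuations have size $\epsilon\nu^{7/6}\nu^{-1/6}=\epsilon\nu$. Their stress drives rolls of size $\epsilon^2\nu$, and these lift up streaks of size $\epsilon^2$. Inviscid damping removes the velocity normal to the level sets of $U$, but not the tangential velocity. The stress therefore compresses each level curve along its length. For nearly flat curves, ignoring viscosity and $y$-dependence, \eqref{avg} gives $\partial_s^2\theta\approx-\epsilon^2\cT\partial_z^2\theta$. The instability is the buckling of these curves.

\subsection{Outline}\label{outline}

We write $h=\nu^{1/3}$, $N=1/h$ and $\ell=\log(1/\nu)$, and we may assume that $\nu$ is small. A norm without subscript is the $L^2$ norm. Implicit constants may depend on $T$, $M$ and the $g_j$. The notation $a\preceq b$ means $a\lesssim\ell^Cb$. The absolute constant $\kappa>0$ may decrease from line to line. The sharp cutoff to frequencies of size at most $R$ is $P_{\le R}$.

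\medskip\noindent\emph{Coordinates.}
Given a small streak $\theta$, let $\Phi(x,Y,z)=(x,Y+\zeta(Y,z),z)$ be the inverse of $(x,y,z)\mapsto(x,y+\theta,z)$. Put
\[
J=1+\zeta_Y,\qquad A=\begin{pmatrix}J&0&0\\0&1&-\zeta_z\\0&0&J\end{pmatrix},\qquad B=J^{-1}AA^T,\qquad\Delta_\zeta=J^{-1}\nabla\cdot B\nabla .
\]
We use the same letter for a function and for its composition with $\Phi$, and we work with the Piola transform $u=Aw$. Likewise $g_\zeta=A(g\circ\Phi)$. The field $u$ is divergence free in $(x,Y,z)$, the derivative $w\cdot\nabla$ becomes $J^{-1}u\cdot\nabla$, and the Laplacian becomes $\Delta_\zeta$. The equations linearized at $(y+\theta,0,0)$ take the form
\begin{equation}\label{Lzeta}
\partial_tu=\cL_\zeta u:=-Y\partial_xu-u^2e_1-B\nabla p+\nu A\Delta_\zeta A^{-1}u,\qquad\nabla\cdot B\nabla p=-2\partial_xu^2 .
\end{equation}
The Leray projector becomes $\PP_\zeta G=G-B\nabla(\nabla\cdot B\nabla)^{-1}\nabla\cdot G$.

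\medskip\noindent\emph{Norms.}
Let $K=(k,\eta,m)$ be dual to $(x,Y,z)$. For $k\ne0$ put $\xi=\eta\operatorname{sgn}k$, $\xi_+=\max(\xi,0)$, and
\[
\Lambda=(k^2+m^2)^{1/2},\qquad\mu=\min\Big\{\big(1+\xi_+^2/\Lambda^2\big)^{1/2},\,2N\Big\},\qquad\fd^2=\frac{|k|\Lambda}{|K|^2}.
\]
The weight $\mu$ penalizes the waves that the shear will unmix. It satisfies $1\le\mu\le\min(|K|/\Lambda,2N)$. For vector fields with zero $x$-average define
\[
\|u\|_{X^\sigma}=\big\||K|^\sigma\mu\Lambda^\gamma(k\hat u^1,\Lambda\hat u^2,\Lambda\hat u^3)\big\|,\qquad X=X^0,
\]
\[
\cD(u)=h\|u\|_X^2+\nu\|u\|_{X^1}^2+\|\fd u\|_X^2,\qquad\tn{u}_I^2=\sup_I\|u\|_X^2+\int_I\cD(u)\,dt .
\]
Forces on a time interval $I$ are measured in the sum spaces
\[
\cZ(I)=L^1_tX+\nu^{1/2}L^2_tX^{-1},\qquad\cZ_+(I)=\cZ(I)+\fd L^2_tX .
\]
Thus $\|G\|_{\cZ_+}$ is the infimum of $\|G_1\|_{L^1X}+\nu^{-1/2}\|G_2\|_{L^2X^{-1}}+\|\fd^{-1}G_3\|_{L^2X}$ over all decompositions $G=G_1+G_2+G_3$. When $\nu=0$ we take $h=0$, $N=\infty$ and $G_2=0$.

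\medskip\noindent\emph{The regular part of the streak.}
Our uniform bounds on $\theta^\nu$ are too weak to use it as a coordinate. We write $\theta^\nu=\theta_1+\nu\theta_2$, where $\theta_1(0)=\theta_{in}$, $\theta_2(0)=0$, and
\[
(\partial_s+V^\nu\cdot\nabla-\Delta)\theta_1=-V^{\nu,2},\qquad(\partial_s+V^\nu\cdot\nabla-\Delta)\theta_2=-f^1 .
\]
Set
\[
L=N^{9/8},\qquad\Theta=P_{\le L}\theta_1,\qquad\psi=\nu^{-1}(\theta^\nu-\Theta),\qquad\mathbf b=(\psi,V^\nu).
\]
Let $\zeta(t)$ correspond to $\Theta(t)$. It is adapted and $C^1$ in time, and \eqref{fastslow} gives
\begin{equation}\label{ueq}
\begin{aligned}
du&=\cL_{\zeta(t)}u\,dt-\nu\PP_\zeta A\mathcal R\,dt+\epsilon h^{1/2}\sum_jg_{j,\zeta}\,dW^j_t,\\
\mathcal R&=J^{-1}\big[P_{\neq}(u\cdot\nabla w)+(A\mathbf b)\cdot\nabla w+u\cdot\nabla\mathbf b-(\partial_s\zeta)\partial_Yw\big]-A^{-1}(\partial_sA)w .
\end{aligned}
\end{equation}

\medskip\noindent\emph{Stopping time and frozen processes.}
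Let $t_n=nN\ell^2$ and $I_n=[t_n,t_{n+2}]$. Let $\tau$ be the supremum of the times $t\le T/\nu$ such that the strong solution exists on $[0,t]$ and satisfies there
\begin{equation}\label{boot}
\|\Theta\|_{H^{3+3\gamma}}<2c_0,\qquad\|V^\nu\|_{H^{3/4}}<M+1,\qquad\tn{u}_{I_n\cap[0,t]}<\ell^2\ \text{ for all }n .
\end{equation}
Write $I_n^\tau=I_n\cap[0,\tau)$. Put $\zeta_n=P_{\le N^{\kappa_0}}\zeta(t_n)$ if $t_n<\tau$, and $\zeta_n=0$ otherwise. The small absolute constant $\kappa_0$ is fixed in the proof of Proposition \ref{key:stress}. On $I_n$ let
\[
dZ_n=\cL_{\zeta_n}Z_n\,dt+\epsilon h^{1/2}\sum_jg_{j,\zeta_n}\,dW^j_t,\qquad Z_n(t_n)=0 .
\]
This process is Gaussian conditionally on the past up to time $t_n$. An event has \emph{overwhelming probability} if its complement has probability $O(\nu^n)$ for every $n$. The proof rests on three propositions.

\begin{proposition}\label{key:error}
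Almost surely, $\|\nu\PP_\zeta A\mathcal R\|_{\cZ(I_n^\tau)}\lesssim\nu^\kappa$ for all $n$.
\end{proposition}

\begin{proposition}\label{key:frozen}
With overwhelming probability, for all $n$,
\[
\tn{u}_{I_n^\tau}\lesssim\ell,\qquad\|u(t)-Z_n(t)\|_X\lesssim\nu^\kappa\quad\text{for }t\in I_n^\tau,\ t\ge t_{n+1}.
\]
\end{proposition}

In the new coordinates $\bt=(\zeta_z,1)$ and $w^\perp=w^3\bt+u^2e_2$. Since $f=J^{-1}(\partial_Y\overline{u^2w}+\partial_z\overline{u^3w})$, we have $f^\perp=f_{\rm tan}+f_{\rm nor}$, with
\begin{equation}\label{fsplit}
f_{\rm tan}=J^{-1}\partial_z\big(J\,\overline{(w^3)^2}\,\bt\big),\qquad f_{\rm nor}=J^{-1}\big(\partial_Y\overline{u^2w^\perp}+\partial_z\overline{u^2u^3}\,e_2\big).
\end{equation}
Inviscid damping makes $f_{\rm nor}$ small on average in time. The other part converges.

\begin{proposition}\label{key:stress}
With overwhelming probability, $\big\|f_{\rm tan}-\epsilon^2F[\Theta]\big\|_{L^{20}_s(0,\nu\tau;\,H^{-3/4})}\lesssim\nu^\kappa$.
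\end{proposition}

The argument closes because of a count of derivatives. The linear theory of Section \ref{sec:energy} needs only slightly more than three derivatives of the streak. The force $f_{\rm tan}$ contains no derivative across the level curves, so it is more regular than $H^{-1}$. The two parabolic equations then gain almost four derivatives.

Section \ref{sec:frozen} computes the stress of the frozen process. Section \ref{sec:avg} treats the averaged system and its instability. Section \ref{sec:proof} proves the three propositions and the main results.

\section{The Energy Structure and \textit{a priori} Estimates}\label{sec:energy}

If $u$ is divergence free, then at each frequency
\begin{equation}\label{equiv}
k^2|\hat u^1|^2+\Lambda^2|\hat u^2|^2+\Lambda^2|\hat u^3|^2\approx|K|^2|\hat u^2|^2+\Lambda^2|\hat u^3|^2 .
\end{equation}
Since $\fd|K|\ge1$, it follows that
\begin{equation}\label{basic}
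\||K|\Lambda^\gamma u^2\|\lesssim\|u\|_X,\qquad\|u^2\|_{L^2_tL^2}\lesssim\tn u,\qquad\|u\|_{L^2_tX^\sigma}\le N^{1/2+\sigma}\tn u\quad(0\le\sigma\le1).
\end{equation}
For any field $G$, the bound $\mu\le|K|/\Lambda$ gives
\begin{equation}\label{Xminus}
\|G\|_{X^{-1}}\le\big\|\Lambda^\gamma(k\Lambda^{-1}G^1,G^2,G^3)\big\| .
\end{equation}

\subsection{Multipliers and Products}

\begin{lemma}\label{lem:mult}
Let $\varpi=|K|^\sigma\mu\Lambda^b$, with $\sigma\in\{-1,0,1\}$ and $b\in\{\gamma,\frac12+\gamma,1+\gamma\}$. For $c=c(Y,z)$, on each mode $k\neq 0$ and uniformly in $k$ and $\nu$,
\[
\|\varpi(c\phi)\|\lesssim\|c\|_{H^{2+2\gamma}}\|\varpi\phi\| .
\]
\end{lemma}

\begin{proof}
Write $K=K'+K''$, where $K''=(0,\eta'',m'')$ is the frequency of $c$. For fixed $k$, the functions $\Lambda$ and $(\Lambda^2+\xi_+^2)^{1/2}$ are $1$-Lipschitz and at least $1$. So $\Lambda$ and $\mu\Lambda$ grow at most by a factor $C\langle K''\rangle$ from $K'$ to $K$. The same is true of $\mu$, because
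\[
\frac{\xi_+}{\Lambda(K)}\lesssim\langle m''\rangle\frac{\xi'_+}{\Lambda(K')}+|\eta''| .
\]
Hence
\begin{equation}\label{ratio}
\varpi(K)\lesssim\langle K''\rangle^{1+\gamma}\varpi(K')
\end{equation}
if $\sigma=0$ or if $|K''|\le|K'|/2$.

Suppose that $|K''|>|K'|/2$, so that $|K|\le3|K''|$. If $\sigma=-1$, then $\varpi(K)\le|K|^\gamma$ and $\varpi(K')\ge|K'|^{-1}$, and \eqref{ratio} holds again. If $\sigma=1$, then $\varpi(K)\le|K|^{2+\gamma}$ and $\varpi(K')\ge|K'|$, so
\[
\varpi(K)\lesssim|K''|^{2+2\gamma}|K'|^{-1-\gamma}\varpi(K').
\]
Since $\langle(\eta,m)\rangle^{-1-\gamma}$ is square integrable, Young's inequality concludes in both cases.
\end{proof}

From now on $\|\zeta\|_{H^{3+2\gamma}}\le\delta_0$, where $\delta_0$ is a small absolute constant. We choose $c_0$ so that $\|\theta\|_{H^{3+3\gamma}}\le2c_0$ implies $\|\zeta\|_{H^{3+3\gamma}}\le\delta_0/2$.

The matrices $A^{\pm1}$ do not couple the first component to the other two. By Lemma \ref{lem:mult} and interpolation, they and $J^{\pm1}$ are therefore bounded on $X^\sigma$ for $|\sigma|\le1$. Let $\mathbf R=\nabla\Delta^{-1}\nabla\cdot$ and
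\[
\mathbf Q_\zeta=B\big(I+\mathbf R(B-I)\big)^{-1}.
\]
By the Neumann series, $\mathbf Q_\zeta$ is bounded and analytic in $\zeta$ on each of the weighted spaces of Lemma \ref{lem:mult}. We have $\PP_\zeta=I-\mathbf Q_\zeta\mathbf R$ and $\Lambda|\mathbf R\hat G|\le|k\hat G^1|+\Lambda|\hat G^\perp|$. Thus $\PP_\zeta$ is bounded on $X$ and on $X^{-1}$.

The pressure term in \eqref{Lzeta} is $-B\nabla p=2\mathbf Q_\zeta\nabla\Delta^{-1}\partial_xu^2$. Note that
\[
\fd^{-1}\mu\Lambda^{1+\gamma}=|k|^{-1/2}|K|\mu\Lambda^{1/2+\gamma},\qquad \fd^{-1}\Lambda\frac{|k|}{|K|}=\fd|K| .
\]
Lemma \ref{lem:mult} and \eqref{equiv} therefore give
\begin{equation}\label{pertbounds}
\|\fd^{-1}B\nabla p\|_X\lesssim\|\fd u\|_X,\qquad\|A\Delta_\zeta A^{-1}u\|_{X^{-1}}\lesssim\|u\|_{X^1},
\end{equation}
and both operators are analytic in $\zeta$ in these norms. In particular, also when $\zeta$ and $\zeta'$ depend on time,
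\begin{equation}\label{Ldiff}
\|(\cL_\zeta-\cL_{\zeta'})u\|_{\cZ_+(I)}\lesssim\sup_I\|\zeta-\zeta'\|_{H^{3+2\gamma}}\,\tn u_I .
\end{equation}

In the next lemma we put $\Lambda=\max(1,|m|)$ and $|K|=(\Lambda^2+\eta^2)^{1/2}$ when $k=0$.

\begin{lemma}\label{lem:prod}
Let $\alpha=1-\gamma/2$. If one of the functions $\phi_1,\phi_2$ is independent of $x$, then
\begin{equation}\label{prod}
\|\Lambda^\gamma(\phi_1\phi_2)\|\lesssim\|\Lambda^\gamma\phi_1\|\,\||K|^\alpha\Lambda^\gamma\phi_2\| .
\end{equation}
In general \eqref{prod} holds with a factor $\langle k\rangle$ inserted in either one of the norms on the right. Moreover, for $c=c(Y,z)$,
\begin{equation}\label{prod2}
\|cG\|_{X^{-1}}\lesssim\|c\|_{H^{5/8}}\|G\|_X .
\end{equation}
\end{lemma}

\begin{proof}
Fix the $x$-frequencies of the two factors. We have $\Lambda(K)^\gamma\lesssim\Lambda(K')^\gamma+\Lambda(K'')^\gamma$ and $\int|K''|^{-2\alpha}d\eta''\lesssim\langle m''\rangle^{1-2\alpha}$. By Cauchy--Schwarz, \eqref{prod} follows for these frequencies from
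\[
\sup_m\sum_{m''}\big(\langle m''\rangle^{-2\gamma}+\langle m-m''\rangle^{-2\gamma}\big)\langle m''\rangle^{1-2\alpha}<\infty .
\]
This holds because $2\gamma+2\alpha-1>1$. Now sum in $k$, using $\ell^1*\ell^2\subset\ell^2$.

For \eqref{prod2} we use \eqref{Xminus}. At fixed $(k,Y)$,
\[
\|\Lambda^\gamma(cG^\perp)\|_{L^2_z}\lesssim\|c\|_{H^\gamma_z}\|\Lambda^{1+\gamma}G^\perp\|_{L^2_z},\qquad\|\Lambda^{\gamma-1}(cG^1)\|_{L^2_z}\lesssim\|c\|_{L^2_z}\|G^1\|_{L^2_z}.
\]
Finally, $H^{5/8}\subset L^\infty_YH^{1/8}_z$ by the trace theorem.
\end{proof}

\subsection{The Linear Energy}

\begin{proposition}\label{prop:lin}
Let $\nu\in[0,1]$, and let $\zeta$ be independent of time. For divergence-free data and forces, the equation $\partial_tu=\cL_\zeta u+G$ on an interval $I$ starting at $t_*$ has a unique solution with $\tn u_I<\infty$, and
\[
\tn u_I\lesssim\|u(t_*)\|_X+\|G\|_{\cZ_+(I)} .
\]
The propagator satisfies $\|S^\nu_\zeta(t)\|_{X\to X}\lesssim e^{-cht}$. As an operator from $X$ to the space with norm $\tn\cdot_{[0,\infty)}$, it depends smoothly on $\zeta\in H^{3+2\gamma}$, with derivatives bounded uniformly in $\nu$.
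\end{proposition}

\begin{proof}
Let $\mathcal M=\exp(\arctan(\xi/\Lambda)+\arctan(h\xi))$ and
\[
\cE(u)=\sum_{k,m}\int\mathcal M\mu^2\Lambda^{2\gamma}\big(16|K|^2|\hat u^2|^2+\Lambda^2|\hat u^3|^2\big)d\eta .
\]
By \eqref{equiv}, $\cE(u)\approx\|u\|_X^2$. Take first $\zeta=0$ and $G=0$. Along the characteristics $\dot\xi=-|k|$,
\begin{equation}\label{couette}
\frac d{dt}\big(|K|^2\hat u^2\big)=-\nu|K|^4\hat u^2,\qquad\frac d{dt}\hat u^3=\frac{2km}{|K|^2}\hat u^2-\nu|K|^2\hat u^3 .
\end{equation}
The logarithmic derivative of $|K||\hat u^2|$ is $|k|\xi|K|^{-2}-\nu|K|^2$. There are three cases.
\begin{itemize}
\item If $\xi\le0$, the first term is nonpositive and $\mu=1$.
\item If $\xi>0$ and $\mu=|K|/\Lambda$, the first term is cancelled by $\dot\mu/\mu$.
\item If $\mu=2N$, then $|K|\ge2N\Lambda$. The first term is at most $h/2$, while $\nu|K|^2\ge4h$.
\end{itemize}
So $\mu|K||\hat u^2|$ decays at a rate at least $\nu|K|^2/2$. For the third component, $\mu$ is nonincreasing and the source of $\Lambda\hat u^3$ is at most $2\fd^2|K||\hat u^2|$. Finally,
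\[
-\frac{\dot{\mathcal M}}{\mathcal M}=\fd^2+\frac{h|k|}{1+h^2\xi^2},\qquad\frac h{1+h^2\xi^2}+\nu\xi^2\ge h .
\]
The inequality $4ab\le8a^2+b^2/2$ absorbs the source, and we obtain
\begin{equation}\label{energy}
\frac d{dt}\cE(u)+c\,\cD(u)\le0 .
\end{equation}
A force adds at most $C\|G\|_{\cZ_+}\tn u$ to the time integral of the right side. This proves the estimate for $\zeta=0$.

For small $\zeta$, treat $(\cL_\zeta-\cL_0)u$, which is divergence free, as a force. By \eqref{Ldiff}, a Neumann series gives existence, uniqueness, the estimate and the smooth dependence on $\zeta$. By \eqref{pertbounds} and analyticity, this force contributes at most $C\delta_0\cD(u)$ to $\frac d{dt}\cE$. So \eqref{energy} persists, which gives the exponential decay.
\end{proof}

\begin{lemma}\label{lem:conv}
Let $\zeta$ be measurable with respect to the past at time $t_n$. Let $G_j$ be adapted and divergence free, with $\|G_j\|_X\le\delta$ for a constant $\delta$. Suppose that
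\[
dr=\cL_\zeta r\,dt+h^{1/2}\sum_jG_j\,dW^j_t,\qquad r(t_n)=0 .
\]
Then $\tn r_{I_n}\lesssim\delta\ell$ with probability at least $1-e^{-\ell^2}$.
\end{lemma}

\begin{proof}
Apply It\^o's formula to $\cE$, in the variable $x-tY$, where the transport term disappears. By \eqref{energy} and $h|I_n|=2\ell^2$,
\[
\cE(r(t))+c\int_{t_n}^t\cD(r)\le C\delta^2\ell^2+\mathfrak M_t .
\]
The martingale $\mathfrak M$ satisfies $\langle\mathfrak M\rangle_t\le C\delta^2\int h\|r\|_X^2\le C\delta^2\int\cD(r)$. Take $\lambda=c/(C\delta^2)$. By the exponential martingale inequality, $\mathfrak M_t\le\frac\lambda2\langle\mathfrak M\rangle_t+\ell^2/\lambda$ for all $t$, outside an event of probability $e^{-\ell^2}$.
\end{proof}

\subsection{Nonlinear Estimates}

Here $u$ is divergence free, $w=A^{-1}u$, and $\zeta$ may depend on time. The next lemma shows that fluctuations of size $\nu$ interact only weakly with each other.

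\begin{lemma}\label{lem:nl}
$\|\nu P_{\neq}(u\cdot\nabla w)\|_{\cZ(I)}\lesssim\nu^\kappa\tn u_I^2$.
\end{lemma}

\begin{proof}
We start with $u^1\partial_xw+u^3\partial_zw$ and use \eqref{Xminus}. In the first component write
\begin{equation}\label{trick}
u^3\partial_zw^1=\partial_z(u^3w^1)-w^1\partial_zu^3,
\end{equation}
and note that $|k\Lambda^{-1}m|\le|k|$. It then suffices to bound terms $\|\Lambda^\gamma(\phi_1\phi_2)\|$, where $\phi_1$ is a component of $\partial_xu$, $\partial_xw$, $\partial_zu^\perp$ or $\partial_zw^\perp$, and $\phi_2$ is a component of $u$ or $w$. We have $\|\Lambda^\gamma\phi_1\|\lesssim\|u\|_X$ and $\|k|K|^\alpha\Lambda^\gamma\phi_2\|\lesssim\|u\|_{X^\alpha}$. By Lemma \ref{lem:prod} and \eqref{basic}, the contribution to the $\cZ$ norm is at most
\[
C\nu^{1/2}\|u\|_{L^\infty X}\|u\|_{L^2X^\alpha}\lesssim N^{-\gamma/2}\tn u^2 .
\]

In the remaining term $u^2\partial_Yw$ we split $u^2$ at frequency $R=N^{1/8}$. For the high frequencies, Lemma \ref{lem:prod} and \eqref{basic} give
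\[
\|\Lambda^\gamma(P_{>R}u^2\,\partial_Yw)\|\lesssim\|k\Lambda^\gamma\partial_Yw\|\,\||K|^\alpha\Lambda^\gamma P_{>R}u^2\|\lesssim R^{-\gamma/2}\|u\|_{X^1}\|u\|_X .
\]
This contributes $CR^{-\gamma/2}\tn u^2$. For the low frequencies, $\mu\le2N$ and Young's inequality give
\[
\|P_{\neq}(P_{\le R}u^2\,\partial_Yw)\|_X\lesssim NR^3\|u^2\|\,\|u\|_{X^1}.
\]
By \eqref{basic}, $\nu$ times the $L^1_t$ norm of this is at most $CR^3N^{-1/2}\tn u^2=CN^{-1/8}\tn u^2$.
\end{proof}

\begin{lemma}\label{lem:f}
The force $f=J^{-1}\overline{u\cdot\nabla w}$ and its parts \eqref{fsplit} satisfy
\[
\|f_{\rm tan}\|_{H^{-5/8}}+\|f^1\|_{H^{-13/8}}\lesssim\|u\|_X^2,\qquad\|f_{\rm nor}\|_{H^{-1}}\lesssim\|u^2\|^{1/2}\|u\|_X^{3/2},
\]
\[
\|f^\perp\|+\|f^1\|_{H^{-5/8}}\lesssim\|u\|_X\|u\|_{X^1}.
\]
\end{lemma}

\begin{proof}
We use the embedding $L^1_YL^2_z\subset H^{-5/8}$, and the fact that $\|u\|_X$ controls $u^\perp$ and $w^\perp$ in $L^2_{x,Y}H^1_z$. Thus $\overline{(w^3)^2}\in L^1_YH^1_z$ and $\overline{u^\perp w^1}\in L^1_YL^2_z$, which gives the first bound. The second follows from
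\[
\|\overline{u^2w^\perp}\|\lesssim\|u^2\|_{L^2_xL^\infty_YL^2_z}\|w^\perp\|_{L^2_{x,Y}L^\infty_z}\lesssim\|u^2\|^{1/2}\|\partial_Yu^2\|^{1/2}\|u\|_X .
\]
The bound on $f^\perp$ in $L^2$ follows from Lemma \ref{lem:prod} as in the previous proof, with no splitting of $u^2$. Finally $\overline{u^1\partial_xw^1}=0$, so $f^1=J^{-1}\overline{u^\perp\cdot\nabla w^1}$. Its $L^1_YL^2_z$ norm is at most $C\|u\|_X\|u\|_{X^1}$.
\end{proof}

\section{Analysis of the Fast Process with Frozen Streak}\label{sec:frozen}

In this section $\zeta$ is deterministic and independent of time. Let $q_j^\nu(t)=S^\nu_\zeta(t)g_{j,\zeta}$. The map $\zeta\mapsto g_{j,\zeta}$ is smooth from $H^{3+2\gamma}$ to $H^2\subset X$. So $q^\nu_j$ depends smoothly on $\zeta$, and linearly on $g_j$, in the norm $\tn\cdot=\tn\cdot_{[0,\infty)}$.

Higher regularity comes from a symmetry. If $\zeta$ and $g_j$ are both translated by $(\rho_2,\rho_3)\in\Sigma$, the solution becomes $q_j^\nu(t,x+t\rho_2,Y+\rho_2,z+\rho_3)$. Differentiating in $\rho$ and writing $\Gamma=\partial_Y+t\partial_x$, we obtain
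\begin{equation}\label{Gamma}
\tn{\Gamma q^\nu_j}+\tn{\partial_zq^\nu_j}\lesssim1+\|\zeta\|_{H^{4+2\gamma}}\qquad(0\le\nu\le1).
\end{equation}

\begin{proposition}\label{prop:scat}
The limits \eqref{scat} exist. Write $\tilde\cT[\zeta]=\cT[\theta]\circ\Phi$ and $\tilde F[\zeta]=F[\theta]\circ\Phi$. The maps
\[
\zeta\mapsto a_{j,k}\circ\Phi\in L^2_YH^1_z,\qquad\zeta\mapsto\tilde\cT[\zeta]\in L^1_YH^1_z,\qquad\zeta\mapsto\tilde F[\zeta]\in H^{-5/8}
\]
are smooth, with bounded derivatives, on the ball of radius $\delta_0$ in $H^{3+2\gamma}$. On the part of this ball lying in $H^{4+2\gamma}$, the map $\tilde F$ is smooth from $H^{4+2\gamma}$ to $H^{3/8}$. Moreover
\[
\|\tilde F[\zeta]\|_{H^{3/8}}\lesssim1+\|\zeta\|_{H^{4+2\gamma}},\qquad\|a_{j,k}\|_{H^2}\lesssim(1+\|\zeta\|_{H^6})^2 .
\]
\end{proposition}

\begin{proof}
Let $q=q_j^0$. Then $(\partial_t+Y\partial_x)q^3=\Pi$, where $\Pi=-(B\nabla p)^3$. By \eqref{pertbounds}, $\fd^{-1}\Lambda\Pi$ lies in $L^2_tL^2$ and depends smoothly on $\zeta$. We have
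\[
\int_\R\fd^2(k,\eta-kt,m)\,dt=\pi .
\]
By Cauchy--Schwarz along characteristics, $\int_0^\infty\Pi(t,x+tY,Y,z)\,dt$ converges in $\Lambda^{-1}L^2$, with norm at most $\sqrt\pi\,\|\fd^{-1}\Lambda\Pi\|_{L^2L^2}$. Since $w_j^3=q^3/J$, this proves that $a_{j,k}$ exists and is smooth in $\zeta$. Next,
\begin{equation}\label{Ftilde}
\tilde\cT=c_*\mathcal G^{-1/3}\sum_{j,k}|k|^{-2/3}|a_{j,k}|^2,\qquad \mathcal G=\frac{1+\zeta_z^2}{J^2},\qquad\tilde F=J^{-1}\partial_z\big(J\tilde\cT\bt\big).
\end{equation}
The last formula holds because the Piola transform of $\bt$ is $Je_3$. The sum is finite, $H^1(\T)$ is an algebra and $\nabla\zeta\in W^{1,\infty}$. This gives the claims on $\tilde\cT$, and on $\tilde F$ in $H^{-5/8}$.

As functions of $(\zeta,g)$, both $a_{j,k}$ and $\tilde F$ commute with translations. Hence
\[
\nabla\tilde F=D_\zeta\tilde F[\nabla\zeta]+D_g\tilde F[\nabla g],
\]
which gives the claims in $H^{3/8}$. Differentiating $a_{j,k}$ twice in the same way gives the last bound.
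\end{proof}

We now describe the viscous solutions up to the time at which they are dissipated. Let
\[
\phi_j(t)=\sum_ka_{j,k}\,e^{ik(x-tY)}e^{-\nu k^2\mathcal Gt^3/3},\qquad R=1+\|\zeta\|_{H^6}.
\]

\begin{lemma}\label{lem:wkb}
Let $\omega_j^\nu=(q_j^\nu)^3/J$. Then $\|\omega^\nu_j(t)-\phi_j(t)\|\lesssim R^CN^{-1/4}$ for all $t\ge N^{1/2}$.
\end{lemma}

\begin{proof}
We drop the index $j$ and put $t_*=N^{1/2}$. The Cartesian component $\omega^\nu$ solves
\[
(\partial_t+Y\partial_x-\nu\Delta_\zeta)\omega^\nu=-J^{-1}(B\nabla p)^3 .
\]
By ellipticity and the identity $t\partial_x=\Gamma-\partial_Y$,
\[
\|\nabla p\|\lesssim\|\partial_x(q^\nu)^2\|_{H^{-1}}\le t^{-1}\big(\|\Gamma(q^\nu)^2\|+\|(q^\nu)^2\|\big).
\]
So \eqref{basic} and \eqref{Gamma} give $\int_{t_*}^\infty\|\nabla p\|\,dt\lesssim RN^{-1/4}$, for every $\nu\in[0,1]$. Using this with $\nu=0$, and noting that $\nu t_*^3=N^{-3/2}$, we find
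\[
\|\omega^0(t_*)-\phi(t_*)\|\lesssim RN^{-1/4}.
\]
The difference $q^\nu-q^0$ solves the viscous equation with force $\nu A\Delta_\zeta A^{-1}q^0$. Only finitely many $k$ occur, so \eqref{Gamma} gives $\|q^0(t)\|_{X^1}\lesssim R\langle t\rangle$. By Proposition \ref{prop:lin},
\[
\|\omega^\nu(t_*)-\omega^0(t_*)\|\lesssim R\nu^{1/2}t_*^{3/2}=RN^{-3/4}.
\]

It remains to propagate the bound beyond $t_*$. The coefficient of $\partial_Y^2$ in $\Delta_\zeta$ is $\mathcal G$. The terms of order $\nu t^2$ therefore cancel when the operator is applied to $\phi$, and
\[
\|(\partial_t+Y\partial_x-\nu\Delta_\zeta)\phi\|\lesssim R^C\nu\langle t\rangle e^{-c\nu t^3}.
\]
The time integral of the right side is $O(R^Ch)$. The semigroup generated by $\nu\Delta_\zeta-Y\partial_x$ is a contraction on $L^2(J\,dx\,dY\,dz)$, so Duhamel's formula concludes the proof.
\end{proof}

The stress of the frozen process concentrates around its mean at each fixed time, with no time average.

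\begin{proposition}\label{prop:stress}
Let $\Omega(t)=h^{1/2}\sum_j\int_0^t\omega^\nu_j(t-t')\,dW^j_{t'}$. For $N\ell^2\le t\le2N\ell^2$ and $p<\infty$,
\[
\Big(\E\big\|\overline{\Omega(t)^2}-\tilde\cT[\zeta]\big\|_{H^{-3}}^p\Big)^{1/p}\le C_pR^CN^{-1/8},
\]
where the exponent $C$ is absolute.
\end{proposition}

\begin{proof}
The quantity inside the norm is a Hilbert-valued Gaussian polynomial of degree two. By hypercontractivity it suffices to treat $p=2$. Define $\Omega_0$ like $\Omega$, with $\phi_j$ in place of $\omega_j^\nu$. Both $\phi_j$ and $\omega^\nu_j$ are $O(e^{-cht})$ in $L^2$. By Lemma \ref{lem:wkb},
\[
\E\|\Omega\|^2+\E\|\Omega_0\|^2\lesssim1,\qquad\E\|\Omega-\Omega_0\|^2\preceq R^CN^{-1/2}.
\]
These variables are Gaussian and $L^1\subset H^{-3}$, so we may replace $\Omega$ by $\Omega_0$. Its mean square is
\[
\E\,\overline{\Omega_0^2}=\sum_{j,k}|a_{j,k}|^2\int_0^{ht}e^{-2k^2\mathcal Gr^3/3}\,dr .
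\]
This differs from $\tilde\cT[\zeta]$ by $O(e^{-c\ell^6})$ in $L^1$. The fluctuation is a double Wiener integral, so
\[
\E\big\|\overline{\Omega_0^2}-\E\,\overline{\Omega_0^2}\big\|_{H^{-3}}^2=2h^2\sum_{i,j}\int_0^t\!\!\int_0^t\big\|\overline{\phi_i(t')\phi_j(t'')}\big\|_{H^{-3}}^2\,dt'\,dt'' .
\]
The $x$-average on the right is a finite sum of terms $e^{-ikY(t'-t'')}\Xi$, with $k\ne0$ and $\|\Xi\|_{W^{1,1}}\lesssim R^C$. Since $H^3\subset W^{1,\infty}$, one integration by parts in $Y$ bounds its $H^{-3}$ norm by $CR^C\langle t'-t''\rangle^{-1}$. The variance is therefore $O(R^Ch^2t)=O(R^Ch\ell^2)$.
\end{proof}

\section{Analysis of the Averaged System}\label{sec:avg}

\subsection{Well-Posedness}

\begin{lemma}\label{lem:F}
For $\theta,\theta'$ in the ball of radius $2c_0$ in $H^{3+3\gamma}$,
\begin{gather}
\|F[\theta]\|_{H^{-5/8}}\lesssim1,\qquad\|F[\theta]\|_{H^{3/8}}\lesssim1+\|\theta\|_{H^{4+3\gamma}},\label{Fbound}\\
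\|F[\theta]-F[\theta']\|_{H^{-5/8}}\le C\big(\|\theta'\|_{H^{4+3\gamma}}\big)\|\theta-\theta'\|_{H^{3+3\gamma}}.\label{Flip}
\end{gather}
Suppose that $F[0]=0$, and let $F'=-D\tilde F[0]$. Then $F'$ is bounded from $H^4$ to $H^{1/8}$, and for $\|\theta\|_{H^{4+3\gamma}}\le c_0$,
\begin{equation}\label{Frem}
\|F[\theta]\|_{H^{3/8}}\lesssim\|\theta\|_{H^{4+3\gamma}},\qquad\|F[\theta]-F'\theta\|_{H^{1/8}}\lesssim\|\theta\|_{H^{4+3\gamma}}^{5/4}.
\end{equation}
\end{lemma}

\begin{proof}
We have $F[\theta]=\tilde F[\zeta]\circ\Phi^{-1}$, so \eqref{Fbound} follows from Proposition \ref{prop:scat}. For \eqref{Flip}, write
\[
F[\theta]-F[\theta']=\big(\tilde F[\zeta]-\tilde F[\zeta']\big)\circ\Phi^{-1}+\big(\tilde F[\zeta']\circ\Phi^{-1}-\tilde F[\zeta']\circ\Phi'^{-1}\big)
\]
and apply \eqref{comp1} and \eqref{comp2}.

Now let $F[0]=0$. The first bound in \eqref{Frem} follows from the smoothness of $\tilde F$ with values in $H^{3/8}$. The operator $F'$ maps $H^{3+2\gamma}$ to $H^{-5/8}$ and $H^{4+2\gamma}$ to $H^{3/8}$, hence $H^4$ to $H^{1/8}$. Taylor's formula for $\tilde F$, together with \eqref{comp2} and \eqref{comp3}, shows that $F[\theta]-F'\theta$ is $O(\|\theta\|^2_{H^{4+3\gamma}})$ in $H^{-5/8}$. It is $O(\|\theta\|_{H^{4+3\gamma}})$ in $H^{3/8}$, and we interpolate.
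\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wp}]
The limit \eqref{scat} exists by Proposition \ref{prop:scat}. Write \eqref{avg} as $\partial_s\mathcal W=\Delta\mathcal W+\mathcal N(\mathcal W)$, with $\mathcal W=(\theta,V)$. Consider a bounded subset of $\cY$ on which $\|\theta\|_{H^{3+3\gamma}}\le2c_0$. By Lemma \ref{lem:F}, on this set $\mathcal N$ is bounded in $\cY^{\gamma-2}$ and Lipschitz from $\cY^{-1}$ to $\cY^{\gamma-3}$. By \eqref{heat}, for short times the Duhamel map preserves a small ball of $L^\infty\cY$ around $e^{s\Delta}\mathcal W_{in}$. It is a contraction there in $L^\infty\cY^{-1}$, and the ball is complete for that metric. This gives local existence and uniqueness. Continuity in $\cY$ follows from Duhamel's formula.

While the solution exists, $V$ solves the two-dimensional Navier--Stokes equations with a force bounded in $H^{-5/8}$. The usual energy estimates in $L^2$ and $H^{3/8}$, followed by \eqref{heat}, bound it in $H^{1+4\gamma}\subset L^\infty$ on finite intervals. The tame product estimate and \eqref{Fbound} then give $\|\mathcal N(\mathcal W)\|_{\cY^{\gamma-2}}\lesssim1+\|\mathcal W\|_{\cY}$. So the $\cY$ norm cannot blow up.
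\end{proof}

\subsection{Stability and Instability of Couette Flow}

In this subsection the noise is \eqref{onemode}. If $\theta$ is independent of $z$, then so is $\cT[\theta]$, and $F[\theta]=0$. Let $\mathcal A_\epsilon$ be the linearization of \eqref{avg} at zero:
\[
\mathcal A_\epsilon(\theta,V)=\big(\Delta\theta-V^2,\ \Delta V-\epsilon^2\PP F'\theta\big).
\]
The difference $\mathcal A_\epsilon-\Delta$ is bounded from $\cY$ to $\cY^{\gamma-2}$. Hence $\mathcal A_\epsilon$ generates an analytic semigroup on both spaces, with the same short-time smoothing between them as $e^{s\Delta}$ \cite[Section 1.4]{He}.

\begin{lemma}\label{lem:eig}
If $c_*\epsilon^2>4$, there is $\chi\in C_c^\infty(\R)$ with $\|\chi\|=1$ such that $\mathcal A_\epsilon$ has a positive eigenvalue.
\end{lemma}

\begin{proof}
We first compute $F'$. The mode $k=1$ of $g_\zeta$ is $(0,-\zeta_z,J)\,\chi(Y+\zeta)$. The second component of \eqref{Lzeta} is a closed equation when $\nu=0$, and its data are $O(\zeta)$. To first order, the pressure is therefore given by the Couette evolution \eqref{couette}. Integrating \eqref{couette} in time gives
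\[
a_1=\chi+\chi'\zeta-\mathfrak n(D)(\chi\zeta_z)+O(\zeta^2),\qquad\mathfrak n(\eta,m)=2m(1+m^2+\eta^2)\int_{-\infty}^\eta\frac{d\xi}{(1+m^2+\xi^2)^2}.
\]
Put $b=|\chi|^2$ and $\mathcal Q\theta=2\,\mathrm{Re}\big(\chi^*\,\mathfrak n(D)(\chi\theta_z)\big)$, where $^*$ is complex conjugation. We extend $\mathcal Q$ complex linearly. From \eqref{Ftilde} and $\mathcal G=1-2\zeta_Y+O(\zeta^2)$,
\[
F'\theta=-2c_*\Big(b\theta_{zz},\ \partial_z\big[(b\theta)_y+\tfrac23b\theta_y-\mathcal Q\theta\big]\Big).
\]

We look for an eigenvector with $\theta=\varphi(y)e^{iz}$. Let $H=1-\partial_y^2$ and $\beta=2c_*\epsilon^2>8$. The first equation gives $V^2=-(\lambda+H)\varphi\,e^{iz}$, and $V^3$ is determined by incompressibility. Since $\Delta(\PP G)^2=\partial_z^2G^2-\partial_y\partial_zG^3$, the eigenvalue problem becomes
\begin{equation}\label{eig}
\varphi=\beta\mathcal K_\lambda\varphi,\qquad\mathcal K_\lambda\varphi=(\lambda+H)^{-2}H^{-1}\Big[b\varphi+(b\varphi)''+\tfrac23(b\varphi')'-(\mathcal Q\varphi)'\Big].
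\end{equation}

Take $\chi=\chi_0(y)e^{-i\eta_0y}$, with $\chi_0$ real and even, $\|\chi_0\|=1$ and $\eta_0\geq1$. Then
\[
\mathcal Q\varphi=i\chi_0\big[\mathfrak n(D_y-\eta_0,1)-\mathfrak n(-D_y-\eta_0,1)\big](\chi_0\varphi).
\]
So $\mathcal K_\lambda$ acts on the real even functions in $H^3(\R)$. We have $\mathfrak n(\eta,1)\lesssim\langle\eta\rangle^2$ for all $\eta$, and $\mathfrak n(\eta,1)\lesssim\langle\eta\rangle^{-1}$ for $\eta\le0$. Hence $|\mathfrak n(\pm\eta-\eta_0,1)|\lesssim\langle\eta\rangle^3/\eta_0$, and
\[
\|\mathcal Q\|_{H^3\to L^2}\le C(\chi_0)/\eta_0 .
\]
As the support of $\chi_0$ shrinks to the origin, $b\varphi\to\varphi(0)\delta_{y=0}$ and $b\varphi'\to0$ in $H^{-1}$. The convergence is uniform over even $\varphi$ in the unit ball of $H^3$. Choosing first $\chi_0$ and then $\eta_0$, we obtain
\[
\mathcal K_\lambda\varphi=\varphi(0)G_\lambda+E_\lambda\varphi,\qquad G_\lambda=(\lambda+H)^{-2}H^{-1}(1+\partial_y^2)\delta_{y=0},
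\]
with $\sup_{\lambda\ge0}\|E_\lambda\|_{H^3\to H^3}$ as small as we wish. The functions $G_\lambda$ are bounded in $H^3$, and
\[
G_\lambda(0)=\frac1{2\pi}\int_\R\frac{1-\eta^2}{(\lambda+1+\eta^2)^2(1+\eta^2)}\,d\eta .
\]
This equals $1/8$ at $\lambda=0$ and tends to $0$ as $\lambda\to\infty$.

Let $\varphi_\lambda=(I-\beta E_\lambda)^{-1}G_\lambda$. The real continuous function $\lambda\mapsto\beta\varphi_\lambda(0)$ is uniformly close to $\beta G_\lambda(0)$. Since $\beta>8$, it takes the value $1$ at some $\lambda>0$. For this $\lambda$, the function $\varphi_\lambda$ is a nonzero solution of \eqref{eig}. It lies in $H^\infty$, because $\mathcal K_\lambda$ gains three derivatives.
\end{proof}

\begin{proposition}\label{prop:avginst}
Let $\chi$ be given by Lemma \ref{lem:eig} for $\epsilon=\epsilon_2$.
\begin{enumerate}
\item[(i)] If $\epsilon$ and $\rho=\|\mathcal W_{in}\|_{\cY}$ are small, the solution of \eqref{avg} is global and $\sup_s\|\mathcal W(s)\|_{\cY}\le C\rho$.
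\item[(ii)] If $\epsilon=\epsilon_2$, there is $\delta>0$ with the following property. There are $H^\infty$ data, arbitrarily small in $\cY$, whose solutions satisfy $\sup_{s\le T}\|\mathcal W\|_{\cY}\le c_0$ and $\|\theta(T)\|\ge2\delta$ for some $T$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof, constants do not depend on the length of the time interval.

(i) Let $\mathcal W_1$ be $\mathcal W$ minus its average in $z$. The $z$-average of $V^2$ vanishes, so each quadratic term in \eqref{avg} contains a factor of $\mathcal W_1$. For the same reason, $e^{s\mathcal A_0}(\theta,V)=e^{s\Delta}(\theta-sV^2,V)$ is uniformly bounded on $\cY$. On functions with zero $z$-average it is $O(e^{-3s/4})$. By \eqref{Flip}, applied with $\theta'$ equal to the $z$-average of $\theta$, we have $\|F[\theta]\|_{H^{-5/8}}\lesssim\|\mathcal W_1\|_{\cY^{-1}}$.

Suppose that $\|\mathcal W\|_{\cY}\le C_1\rho$ on an interval, and let $\mathcal N_0=\partial_s\mathcal W-\mathcal A_0\mathcal W$. With $\varrho=\epsilon^2+C_1\rho$, the remarks above and \eqref{Frem} give
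\[
\|\mathcal N_0\|_{\cY^{\gamma-3}}\lesssim\varrho\|\mathcal W_1\|_{\cY^{-1}},\qquad\|\mathcal N_0\|_{\cY^{\gamma-2}}\lesssim\varrho\,C_1\rho .
\]
If $\varrho$ is small, Duhamel's formula and the first bound give $\|\mathcal W_1\|_{\cY^{-1}}\lesssim\rho e^{-s/2}$. By interpolation, $\|\mathcal N_0\|_{\cY^{\gamma/2-2}}\lesssim\varrho\,C_1\rho e^{-cs}$. Duhamel's formula now gives $\|\mathcal W\|_{\cY}\le C\rho+C\varrho\,C_1\rho$. This closes a continuity argument with $C_1=2C$.

(ii) We use the classical passage from linear to nonlinear instability \cite[Section 5.1]{He}. Let $\lambda$ be a point of the spectrum of $\mathcal A_\epsilon$ with maximal real part $\lambda_0$. By Lemma \ref{lem:eig}, $\lambda_0>0$. As a boundary point of the spectrum, $\lambda$ has approximate eigenvectors $\mathcal W_0=(\theta_0,V_0)$ of norm one in $\cY$. They satisfy
\[
V_0=-\epsilon^2(\lambda-\Delta)^{-1}\PP F'\theta_0+o(1),\qquad\theta_0=-(\lambda-\Delta)^{-1}V_0^2+o(1).
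\]
Since $F'$ maps $H^4$ to $H^{1/8}$, it follows that $\|\theta_0\|_{H^4}\gtrsim1$. By interpolation, $\|\theta_0\|\ge c_1>0$.

Given $T$, choose $\mathcal W_0$ such that $\|e^{s\mathcal A_\epsilon}\mathcal W_0-e^{\lambda s}\mathcal W_0\|_{\cY}<c_1/4$ on $[0,T]$. By density we may take it in $H^\infty$. After multiplying it by a phase, $\|\mathrm{Re}(e^{\lambda T}\theta_0)\|\ge\frac12c_1e^{\lambda_0T}$. Take $\mathcal W_{in}=\delta_1e^{-\lambda_0T}\mathrm{Re}\,\mathcal W_0$. We have
\[
\|e^{s\mathcal A_\epsilon}\|_{\cY^{\gamma-2}\to\cY}\lesssim s^{-1+\gamma/2}e^{9\lambda_0s/8}.
\]
By \eqref{Frem}, the nonlinear remainder is $O(\|\mathcal W\|_{\cY}^{5/4})$ in $\cY^{\gamma-2}$. If $\delta_1$ is small, independently of $T$, a continuity argument gives
\[
\|\mathcal W(s)-e^{s\mathcal A_\epsilon}\mathcal W_{in}\|_{\cY}\le C\big(\delta_1e^{\lambda_0(s-T)}\big)^{5/4}\qquad(0\le s\le T).
\]
Thus $\|\mathcal W\|_{\cY}\le3\delta_1\le c_0$ and $\|\theta(T)\|\ge c_1\delta_1/8$. The data tend to zero as $T\to\infty$.
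\end{proof}

\section{Proof of the Main Results}\label{sec:proof}

We return to the setting of Subsection \ref{outline}. All estimates are on $[0,\tau)$. Composition with $\Phi$ preserves $H^\sigma$ for $|\sigma|\le2$, so in this range we do not distinguish the two systems of coordinates.

\subsection{Proofs of the Key Propositions}

For a function $c$ of time and of $(y,z)$, extended by zero outside $[0,\tau)$, let
\[
[c]_\sigma=\sup_t\Big(\frac1{N\ell^2}\int_t^{t+N\ell^2}\|c\|_{H^\sigma}^2\,dt'\Big)^{1/2}.
\]

\begin{lemma}\label{lem:mean}
Let $c$ be $\partial_s\zeta$ or a component of $V^\nu$. Then
\[
\|\theta_1\|_{H^{5/2}}\lesssim1,\qquad\|c\|_{H^{7/8}}+\|\theta_2\|_{H^{1/3}}\preceq1,\qquad[c]_{13/8}+[\psi]_{1+\gamma}\preceq N^{7/8}.
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:f}, \eqref{boot} and \eqref{basic} give
\[
\|f^\perp\|_{H^{-1}}+\|f^1\|_{H^{-13/8}}\preceq1,\qquad[f^\perp]_0+[f^1]_{-5/8}\preceq N .
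\]
By interpolation, $[f^\perp]_{-1/4}+[f^1]_{-7/8}\preceq N^{3/4}$. The kernel in \eqref{heat} is integrable. So Duhamel's formula gains any number of derivatives less than two, both in the supremum norm in time and in $[\,\cdot\,]$.

By \eqref{boot}, $V^\nu\otimes V^\nu$ is bounded in $H^{1/2}$. Hence $\|V^\nu\|_{H^\sigma}\preceq1$ for each $\sigma<1$. Then $\|V^\nu\cdot\nabla V^\nu\|_{H^{-1/4}}\preceq1$, and so $[V^\nu]_{13/8}\preceq N^{3/4}$.

Next, \eqref{boot} and the product law give
\[
\|V^\nu\cdot\nabla\theta_1\|_{H^{3/4}}\lesssim\|\theta_1\|_{H^{5/2}},\qquad\|\nabla\cdot(V^\nu\theta_2)\|_{H^{-11/12}}\lesssim\|\theta_2\|_{H^{1/3}}.
\]
By the singular Gr\"onwall inequality, $\|\theta_1\|_{H^{5/2}}\lesssim1$ and $\|\theta_2\|_{H^{1/3}}\preceq1$. A second application of \eqref{heat} gives $\|\theta_1\|_{H^{3-\gamma}}\preceq1$ and $[\theta_2]_{1+\gamma}\preceq N^{3/4}$. Since $\psi=\theta_2+\nu^{-1}P_{>L}\theta_1$,
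\[
[\psi]_{1+\gamma}\preceq N^{3/4}+N^3L^{-2+2\gamma}\lesssim N^{7/8}.
\]
Finally, the equation for $\theta_1$ gives $\|\partial_s\Theta\|_{H^{7/8}}\preceq1$. Hence $\|\partial_s\Theta\|_{H^{13/8}}\preceq L^{3/4}\le N^{7/8}$. We conclude with the identity $\partial_s\zeta=-J\,(\partial_s\Theta)\circ\Phi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key:error}]
The operators $\PP_\zeta$ and $A^{\pm1}$, and multiplication by $J^{\pm1}$ or $\zeta_z$, are bounded on $X$ and $X^{-1}$. They are therefore bounded on $\cZ$, and we omit them. The term $P_{\neq}(u\cdot\nabla w)$ is covered by Lemma \ref{lem:nl}. With $c$ as in Lemma \ref{lem:mean}, the other terms of $\mathcal R$ are of three kinds.

\emph{Transport terms $c\,\partial_Yw$ and $c\,\partial_zw$.} Split $c$ at frequency $R=N^{1/4}$. By Lemma \ref{lem:mult} and \eqref{prod2},
\[
\|P_{\le R}c\,\partial w\|_X\preceq R^2\|u\|_{X^1},\qquad\|P_{>R}c\,\partial w\|_{X^{-1}}\preceq R^{-1/4}\|u\|_{X^1}.
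\]
By \eqref{basic}, $\|\nu c\,\partial w\|_{\cZ}\preceq R^2N^{-1}+R^{-1/4}\lesssim N^{-1/16}$.

\emph{The terms $u\cdot\nabla V^\nu$ and $(\partial_sA)w$.} They do not couple the first component to the others. By \eqref{prod2}, their $X^{-1}$ norms are bounded by sums of terms $C\|c\|_{H^{13/8}}\|u\|_X$.

\emph{The terms $\psi\partial_xw$ and $(u^2\partial_Y\psi+u^3\partial_z\psi)e_1$.} By \eqref{prod} and \eqref{basic},
\[
\|\Lambda^\gamma(\psi\partial_xw)\|+\|\Lambda^\gamma(u^2\partial_Y\psi)\|+\|\Lambda^\gamma(\psi\partial_xu^3)\|+\|\Lambda^\gamma(\psi\partial_zu^3)\|\lesssim\|\psi\|_{H^{1+\gamma}}\|u\|_X .
\]
In the second term the weight $|K|^\alpha$ falls on $u^2$, and in the others it falls on $\psi$. We rewrite $u^3\partial_z\psi$ as in \eqref{trick}. Then \eqref{Xminus} bounds the $X^{-1}$ norms of these terms by $C\|\psi\|_{H^{1+\gamma}}\|u\|_X$.

By Lemma \ref{lem:mean}, the last two kinds contribute $\preceq\nu^{1/2}N^{1/2}N^{7/8}=N^{-1/8}$ to $\|\nu\mathcal R\|_{\cZ}$.
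\end{proof}

\begin{proof}[Proof of Proposition \ref{key:frozen}]
For $t\in I_n^\tau$, Lemma \ref{lem:mean} gives $\|\zeta(t)-\zeta(t_n)\|_{H^{7/8}}\preceq\nu N$. Since $\zeta$ is bounded in $H^{3+3\gamma}$, interpolation gives
\begin{equation}\label{zetaclose}
\|\zeta(t)-\zeta_n\|_{H^{3+2\gamma}}\lesssim\nu^\kappa .
\end{equation}
On $I_n^\tau$ we use \eqref{ueq} to write
\[
u=Z_n+S^\nu_{\zeta_n}(t-t_n)u(t_n)+r_1+r_2 .
\]
Both $r_1$ and $r_2$ solve the equation with generator $\cL_{\zeta_n}$ and zero data. The force for $r_1$ is $(\cL_\zeta-\cL_{\zeta_n})u-\nu\PP_\zeta A\mathcal R$. The force for $r_2$ is $\epsilon h^{1/2}1_{t<\tau}\sum_j(g_{j,\zeta}-g_{j,\zeta_n})\,dW^j_t$.

Propositions \ref{prop:lin} and \ref{key:error}, with \eqref{Ldiff} and \eqref{zetaclose}, give $\tn{r_1}\lesssim\nu^\kappa$. There are $O(N^2)$ values of $n$. So by Lemma \ref{lem:conv}, with overwhelming probability, $\tn{Z_n}\lesssim\ell$ and $\tn{r_2}\lesssim\nu^\kappa$ for all $n$. For $t\ge t_{n+1}$ the second term is $O(\ell^2e^{-c\ell^2})$ in $X$. This proves the bound on $u-Z_n$.

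It follows that $\|u(t_n)\|_X\lesssim\ell$ whenever $0<t_n<\tau$. Also $\|u(0)\|_X\lesssim\|w_{in}\|_{H^2}\lesssim1$. The decomposition then gives $\tn u_{I_n^\tau}\lesssim\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key:stress}]
Let $J_n=1+\partial_Y\zeta_n$. For $t\in[t_{n+1},t_{n+2})$ put
\[
d(t)=\big\|\overline{(Z_n^3/J_n)^2}-\epsilon^2\tilde\cT[\zeta_n]\big\|_{H^{-3}}.
\]
We have $\|\zeta_n\|_{H^6}\lesssim N^{3\kappa_0}$. Apply Proposition \ref{prop:stress} conditionally on the past at time $t_n$. We fix $\kappa_0$ so small that it yields $\E\,d(t)^p\le C_pN^{-p/16}$ for every $p$. Integrate in $s$ and use Markov's inequality with $p$ large. With overwhelming probability,
\[
\|d\|_{L^{20}_s(\nu t_1,T)}\lesssim N^{-1/32}.
\]

Let $D=\overline{(w^3)^2}-\epsilon^2\tilde\cT[\zeta(t)]$. By Propositions \ref{key:frozen} and \ref{prop:scat} and by \eqref{zetaclose}, $\|D\|_{H^{-3}}\lesssim d(t)+\nu^\kappa$ for $t_1\le t<\tau$. At all times $t<\tau$ we have $\|D\|_{L^1_YH^1_z}\preceq1$, so $D$ and $\partial_zD$ are $\preceq1$ in $H^{-5/8}$. Interpolating between $H^{-5/8}$ and $H^{-4}$,
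\[
\|D\|_{H^{-3/4}}+\|\partial_zD\|_{H^{-3/4}}\preceq\|D\|_{H^{-3}}^{1/27}.
\]
By \eqref{fsplit} and \eqref{Ftilde},
\[
f_{\rm tan}-\epsilon^2F[\Theta]=\bt\,\partial_zD+J^{-1}\partial_z(J\bt)\,D .
\]
Up to additive constants, the two coefficients are bounded in $H^{1+3\gamma}$, so they multiply $H^{-3/4}$. This proves the claim on $[\nu t_1,\nu\tau)$. The initial interval has length $h^2\ell^2$ in slow time, and it contributes $\preceq h^{1/10}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We work on the event where Propositions \ref{key:frozen} and \ref{key:stress} hold. We compare the two mean flows in a norm that gives up one derivative above the frequency $L$:
\[
\|\phi\|_{H_L^\sigma}=\big\|\langle K\rangle^\sigma\langle K/L\rangle^{-1}\hat\phi\big\|\approx\inf_{\phi=\phi_1+\phi_2}\big(\|\phi_1\|_{H^\sigma}+L\|\phi_2\|_{H^{\sigma-1}}\big).
\]
Estimate \eqref{heat} holds in this scale. An operator bounded from $H^\sigma$ to $H^{\sigma'}$ and from $H^{\sigma-1}$ to $H^{\sigma'-1}$ is bounded from $H^\sigma_L$ to $H_L^{\sigma'}$, uniformly in $L$. In the original coordinates, let
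\[
\vartheta=\theta_1-\theta,\qquad\mathcal V=V^\nu-V,\qquad e(s)=\|\vartheta\|_{H_L^{3+3\gamma}}+\|\mathcal V\|_{H_L^{1+4\gamma}}.
\]
Then $e(0)=0$ and
\begin{equation}\label{Thetaclose}
\|\Theta-\theta\|_{H^{3+3\gamma}}\lesssim e+L^{-1}.
\end{equation}
The differences solve
\begin{align*}
(\partial_s-\Delta)\vartheta&=-\mathcal V^2-\mathcal V\cdot\nabla\theta_1-V\cdot\nabla\vartheta,\\
(\partial_s-\Delta)\mathcal V&=-\PP\Big[\nabla\cdot(V^\nu\otimes\mathcal V+\mathcal V\otimes V)+\epsilon^2\big(F[\Theta]-F[\theta]\big)+\big(f_{\rm tan}-\epsilon^2F[\Theta]\big)+f_{\rm nor}\Big].
\end{align*}
The functions $\nabla\theta_1$ and $V$ are bounded in $H^{3/2}$, so the first right side is $O(e)$ in $H_L^{1+4\gamma}$. Multiplication by a function in $H^{3/4}$ maps $H^{1+4\gamma}$ to $H^{3/4}$ and $H^{4\gamma}$ to $H^{-1/4}$. So the divergence term is $O(e)$ in $H_L^{-1/4}$. By \eqref{Flip} and \eqref{Thetaclose}, $F[\Theta]-F[\theta]$ is $O(e+L^{-1})$ in $H^{-5/8}$. None of these bounds contains a logarithm.

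Passing from $H^{-3/4}$ to $H^{1+4\gamma}$ in \eqref{heat} costs the kernel $s^{-7/8-2\gamma}$, which lies in $L^{20/19}(0,T)$. By Proposition \ref{key:stress}, the third term therefore contributes $O(\nu^\kappa)$ to $e$.

It remains to treat $f_{\rm nor}$. By Lemma \ref{lem:f} and \eqref{basic}, $\int_{I_n^\tau}\|f_{\rm nor}\|_{H^{-1}}^4\,dt\preceq1$. Let $\lambda\ge1$ be dyadic. An interval of length $\lambda^{-2}$ in slow time meets $O(1+(h\lambda)^{-2})$ of the intervals $\nu I_n$. On such an interval, H\"older's inequality gives
\[
\int\|f_{\rm nor}\|_{H^{-1}}\,ds\preceq\lambda^{-3/2}\big(\nu+\nu(h\lambda)^{-2}\big)^{1/4}\lesssim\lambda^{-2}h^{1/4}(1+h\lambda)^{1/2}.
\]
For $s\le T$, the heat semigroup is $O(e^{-c\lambda^2s})$ on frequencies $\langle K\rangle\approx\lambda$. So the contribution of $f_{\rm nor}$ to $e$ is
\[
\preceq\sum_\lambda\lambda^{4\gamma}\langle\lambda/L\rangle^{-1}h^{1/4}(1+h\lambda)^{1/2}\lesssim L^{4\gamma}h^{1/4}(hL)^{1/2}\le N^{-1/8}.
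\]

Altogether,
\[
e(s)\lesssim\nu^\kappa+\int_0^s(s-s')^{-1+\gamma/2}e(s')\,ds' .
\]
The singular Gr\"onwall inequality gives $e\lesssim\nu^\kappa$ on $[0,\nu\tau)$.

We can now improve \eqref{boot}. By \eqref{Thetaclose}, $\|\Theta\|_{H^{3+3\gamma}}\le c_0+C\nu^\kappa$. Since $\|\mathcal V\|\le e$ and $\|\mathcal V\|_{H^{7/8}}\preceq1$, we have $\|V^\nu\|_{H^{3/4}}\le M+C\nu^\kappa$. Proposition \ref{key:frozen} gives $\tn u_{I_n^\tau}\le C\ell$. Moreover $X^1\subset L^\infty$ and $H^{1+\gamma}(\Sigma)\subset L^\infty$. So Lemma \ref{lem:mean} shows that
\[
v-v_E=\Theta e_1+\nu(\mathbf b+w)\in L^2(0,\tau;L^\infty),
\]
and the strong solution extends beyond $\tau$. For small $\nu$, continuity forces $\tau=T/\nu$. The bounds in the theorem follow from $\theta^\nu-\theta=\vartheta+\nu\theta_2$ and $\|w\|\lesssim\|u\|_X$. \qed

\subsection{Proofs of Corollary \ref{cor} and Theorem \ref{thm:inst}}

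Let $(\theta,V)$ solve \eqref{avg} with zero data. For fixed $T$ and small $\epsilon$, \eqref{Fbound} and a continuity argument give $\|(\theta,V)\|_{\cY}\lesssim\epsilon^2$ on $[0,T]$. Part (i) of the corollary now follows from Theorem \ref{thm:main}.

For part (ii), choose $T_0\le T$ such that $\|\theta\|_{H^{3+3\gamma}}\le c_0$ on $[0,T_0]$. Suppose that $\theta$ vanishes on this interval. Then $V^2=0$, so $\partial_zV^3=0$ and $V\cdot\nabla V=0$. Hence $(\PP F[0])^2=0$. Since $F[0]=(0,\partial_z\cT[0])$, this means $\partial_y\partial_z^2\cT[0]=0$. As $\cT[0]$ is integrable, it is then independent of $z$, contrary to the hypothesis. So $\theta(T')\ne0$ for some $T'\le T_0$, and Theorem \ref{thm:main} applies.

Theorem \ref{thm:inst} follows by applying Theorem \ref{thm:main} to the solutions given by Proposition \ref{prop:avginst}. \qed

\appendix
\section{Appendix: Well-Posedness and Standard Estimates}\label{app}

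\noindent\emph{Strong solutions.}
Subtract from $v-v_E$ the solution of the stochastic equation linearized at $v_E$. That solution is explicit in Fourier variables and has continuous paths in $H^\infty$. The remainder solves a Navier--Stokes system with smooth random lower-order terms, to which the usual local theory applies path by path. In the $H^n$ energy estimate, Couette flow contributes only bounded lower-order terms. This gives a unique adapted maximal solution in $H^\infty$. It also gives Serrin's criterion: the solution continues as long as $\int\|v-v_E\|_{L^\infty}^2dt$ is finite.

\medskip\noindent\emph{Products and the heat equation on $\Sigma$.}
We use the product law $H^{\sigma_1}\cdot H^{\sigma_2}\subset H^\sigma$. It holds when $\sigma_1+\sigma_2>0$, $\sigma_1\neq1$, $\sigma_2\neq1$ and $\sigma\le\min(\sigma_1,\sigma_2,\sigma_1+\sigma_2-1)$. For $0\le\beta<2$ and $s\le T$,
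\begin{equation}\label{heat}
\Big\|\int_0^se^{(s-s')\Delta}G(s')\,ds'\Big\|_{H^{\sigma+\beta}}\lesssim\int_0^s(s-s')^{-\beta/2}\|G(s')\|_{H^\sigma}\,ds' .
\end{equation}
The singular Gr\"onwall inequality \cite[Lemma 7.1.1]{He} states the following. If a locally bounded $e\geq0$ satisfies $e(s)\le a+b\int_0^s(s-s')^{-\beta/2}e(s')\,ds'$ on $[0,T)$, then $e\le C(b,\beta,T)\,a$.

\medskip\noindent\emph{Changes of variables.}
Let $\theta$ and $\theta'$ be small in $H^{3+3\gamma}$. Composition with $\Phi^{\pm1}$ is bounded on $H^\sigma$ for $-2\le\sigma\le3+3\gamma$, and $\|\zeta\|_{H^{3+3\gamma}}\lesssim\|\theta\|_{H^{3+3\gamma}}$. See \cite{IKT} for $\sigma\geq0$; negative $\sigma$ follow by duality. The identity $\nabla\zeta=-(\nabla\theta/(1+\theta_y))\circ\Phi$ then gives $\|\zeta\|_{H^{4+3\gamma}}\lesssim\|\theta\|_{H^{4+3\gamma}}$. We also use
\begin{gather}
\|\zeta-\zeta'\|_{H^{3+2\gamma}}\le C\big(\|\theta'\|_{H^{4+3\gamma}}\big)\|\theta-\theta'\|_{H^{3+2\gamma}},\label{comp1}\\
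\|G\circ\Phi^{-1}-G\circ\Phi'^{-1}\|_{H^{-5/8}}\lesssim\|G\|_{H^{3/8}}\|\theta-\theta'\|_{H^2},\label{comp2}\\
\|\zeta+\theta\|_{H^{3+2\gamma}}\lesssim\|\theta\|_{H^{4+3\gamma}}^2 .\label{comp3}
\end{gather}
To prove \eqref{comp1}, let $\Phi_r=r\Phi+(1-r)\Phi'$. Since $\zeta=-\theta\circ\Phi$, the mean value formula gives
\[
\Big(1+\int_0^1\theta'_y\circ\Phi_r\,dr\Big)(\zeta-\zeta')=-(\theta-\theta')\circ\Phi .
\]
The same formula, applied to $G(y+\theta,z)-G(y+\theta',z)$ and to $\theta-\theta\circ\Phi$, gives \eqref{comp2} and \eqref{comp3}.

\end{document}
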